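\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\F{\mathscr F}
\newcommand\G{\mathscr G}
\newcommand\Par{\mathcal P}
\newcommand\one{\boldsymbol 1}
\newcommand\ALG{\mathrm{ALG}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Hardness of approximating Ising spin glass Gibbs measures\\ beyond the dynamical threshold}
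\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For tree models of spin glasses, such as the branching random walk, hardness of sampling can be proved against every algorithm that accesses the energy through queries. For mean-field Ising spin glasses, sampling is predicted to become hard at the dynamical threshold $\beta_d$. The known lower bounds, however, assume that the algorithm is stable under perturbations of the disorder, and for the pure $p$-spin model they reach $\beta_d$ only asymptotically as $p\to\infty$.

We prove hardness from $\beta_d$ on, for all algorithms that make at most $cN$ adaptive gradient queries, with no restriction on their computation. The output law of such an algorithm is at total variation distance $1-e^{-\Omega(N)}$ from the Gibbs measure, so the specific relative entropy stays positive. This holds for every pure $p$-spin model with $p\ge3$ and every $\beta>\beta_d$, and for every mixed model between its dynamical and static thresholds.

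The proof shows that these algorithms can only reach solutions of the TAP equations that are marginal or unstable. The same method shows that they cannot exceed the energy given by the extended Parisi formula.

\paragraph{Keywords:} spin glass; Gibbs measure; query complexity; TAP equations; Kullback--Leibler divergence.

\paragraph{MSC2020 subject classifications:} 68Q17, 82D30, 60K35, 60G15.
\end{abstract}

\section{Introduction}

We study the mixed $p$-spin models with Ising spins. A configuration is a point $x\in\{-1,1\}^N$, and its energy $H(x)$ is a polynomial in the spins with independent Gaussian coefficients. The Gibbs measure gives $x$ a weight proportional to $e^{\beta H(x)}$. When $H$ is homogeneous of degree $p$, the model is called pure. The case $p=2$ is the Sherrington--Kirkpatrick (SK) model.

Addario-Berry and Maillard \cite{ABM} asked at which temperature sampling becomes hard in the continuous random energy model (CREM), a simplified spin glass indexed by a tree. Ho and Maillard \cite{HM} treated the branching random walk, and Ho \cite{Ho} the general CREM. In these papers, an algorithm learns about the landscape through queries and is otherwise unrestricted. For $p$-spin models, the predicted answer is an explicit \emph{dynamical threshold} $\beta_d$, which can be much smaller than the static critical point $\beta_c$. Here no tree is given in advance, and a single query carries information about all configurations.

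We prove the hardness side of this prediction in a query model. A query returns the energy and all $N$ local fields at a point of the algorithm's choice. We show that an algorithm with fewer than $cN$ queries a) cannot approximate the Gibbs measure of a pure model with $p\ge3$ at any $\beta>\beta_d$, b) cannot find a strictly stable solution of the Thouless--Anderson--Palmer (TAP) equations, and c) cannot exceed the energy threshold $\ALG$ of message passing algorithms.

\subsection{Notations and main results}

For $x,y\in\R^N$, write $\av{x,y}=\frac1N\sum_ix_iy_i$, $\|x\|^2=\av{x,x}$ and $\av{x}=\frac1N\sum_ix_i$. Functions of real variables act on such vectors coordinatewise, and $\one=(1,\dots,1)$. The letter $Z$ denotes a standard Gaussian variable. A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if, for some $c>0$, its probability is at least $1-e^{-cN}$ for large $N$.

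Fix a nonzero polynomial $\xi(t)=\sum_{p=2}^P\lambda_p^2t^p$. With iid standard Gaussian coefficients, set
\[
H(x)=\sum_{p=2}^P\frac{\lambda_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^N G_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\R^N,
\]
so that $\E[H(x)H(y)]=N\xi(\av{x,y})$. All constants may depend on $\xi$.

\paragraph{Gibbs measures.}
On $\{-1,1\}^N$, let $\mu_\beta(x)=e^{\beta H(x)}/\mathcal Z_\beta$, where $\mathcal Z_\beta$ is the partition function. The free energy and the static critical point are
\[
F(\beta)=\lim_{N\to\infty}\tfrac1N\E\log\mathcal Z_\beta,\qquad
\beta_c=\sup\{\beta:F(\beta)=\log2+\beta^2\xi(1)/2\}.
\]
The dynamical threshold, which goes back to Kirkpatrick and Thirumalai \cite{KT}, is
\[
\beta_d=\inf\{\beta:\varphi_\beta(q)>q\text{ for some }q\in(0,1)\},\qquad
\varphi_\beta(q)=\E\tanh\big(\beta^2\xi'(q)+\beta\sqrt{\xi'(q)}\,Z\big).
\]
For $\xi(t)=t^p$ and $p\to\infty$, one has $\beta_d\sim\sqrt{(2\log p)/p}$, whereas $\beta_c\to\sqrt{2\log2}$.

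\paragraph{Algorithms.}
Let $U$ be a random seed independent of $H$. An \emph{algorithm with $T$ queries} is a sequence $x(1),\dots,x(T)\in\R^N$ in which $x(k)$ is a measurable function of
\[
U\quad\text{and}\quad\big(H(x(j)),\nabla H(x(j))\big)_{j<k}.
\]
Its \emph{output} is $x(T)$, and its \emph{output law} is the law of $x(T)$ given $H$. This is the model of \cite{ABM,HM}, with a gradient supplied at each query. No continuity or computability is assumed. The class contains gradient methods, message passing and discretized diffusions, combined with any rule for rounding, restarting or resampling.

\paragraph{Approximation.}
Write $\mathbf d(\nu\|\mu)$ for the Kullback--Leibler divergence and $d_{\rm TV}$ for the total variation distance. In \cite{HM}, an output law $\nu$ approximates $\mu_\beta$ if $\mathbf d(\nu\|\mu_\beta)$ is negligible compared to the entropy of $\mu_\beta$. This requires $\mathbf d(\nu\|\mu_\beta)=o(N)$. In \cite{AMSsamp}, one asks instead for a coupling under which $o(N)$ spins differ. We rule out both.

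\paragraph{Main results.}
Our main theorem is the following.

\begin{theorem}[Hardness of sampling]\label{thm:sampling}
Let $\beta>\beta_d$. Assume that $\beta\le\beta_c$ or that $\beta^2\xi''(0)<1$. Then there exists $c>0$ such that for $N\ge1/c$, the output law $\nu$ on $\{-1,1\}^N$ of any algorithm with at most $cN$ queries satisfies
\[
\E\big[1-d_{\rm TV}(\nu,\mu_\beta)\big]\le e^{-cN}.
\]
In particular, this holds for $\xi(t)=t^p$, for every $p\ge3$ and every $\beta>\beta_d$.
\end{theorem}

Some condition beyond $\beta_c$ is to be expected. The SK model resembles a CREM with concave covariance, where a divergence $o(N)$ is achievable at all temperatures \cite{Ho}.

\begin{corollary}[Relative entropy and transport]\label{cor:KL}
In the setting of Theorem~\ref{thm:sampling}, there exists $c'>0$ such that for large $N$:
\begin{enumerate}
\item $\mathbf d(\nu\|\mu_\beta)\ge c'N$ with probability at least $1-e^{-c'N}$;
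\item for any coupling, given $H$, of $x\sim\nu$ and $x'\sim\mu_\beta$, the configurations $x$ and $x'$ differ in more than $c'N$ spins with probability at least $1-e^{-c'N}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows from Markov's inequality and the Bretagnolle--Huber inequality $1-d_{\rm TV}(\nu,\mu)\ge\frac12e^{-\mathbf d(\nu\|\mu)}$.

For the second, let $A$ be the event that at most $c'N$ spins differ. Replace the output $x$ by a uniform point of the Hamming ball of radius $c'N$ around it. Let $M$ be the size of this ball and $\nu'$ the new output law. For each $y$, both $\nu'(y)$ and $\mu_\beta(y)$ are at least $\PP(A,\,x'=y\mid H)/M$. Theorem~\ref{thm:sampling} applied to $\nu'$ gives $\PP(A)\le Me^{-cN}$, and $M\le e^{cN/2}$ for small $c'$.
\end{proof}

The obstruction that appears at $\beta_d$ is of independent interest. Call $f\in C^2(\R)$ \emph{admissible} if it is odd and $f,f',f''$ are bounded.

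\begin{definition}\label{def:stable}
A vector $y\in\R^N$ is a \emph{$(\delta,\eta)$-stable fixed point} for $f$ if there exists $b\in\R$ such that, with $q=\|y\|^2$ and $u=\nabla H(y)-by$,
\[
\|y-f(u)\|\le\delta,\qquad\big|b-\xi''(q)\av{f'(u)}\big|\le\delta,\qquad q\ge\eta,\qquad\xi''(q)\|f'(u)\|^2\le1-\eta.
\]
\end{definition}

For $f(u)=\tanh(\beta u)$, the first two conditions are the TAP equations up to an error $\delta$. The last one is the strict de Almeida--Thouless--Plefka stability condition.

\begin{theorem}[Marginality]\label{thm:marginal}
For every admissible $f$ and $\eta>0$, there exists $c>0$ such that for $N\ge1/c$, any algorithm with at most $cN$ queries outputs a $(c,\eta)$-stable fixed point for $f$ with probability at most $e^{-cN}$.
\end{theorem}

\begin{corollary}[Gapped local maxima]\label{cor:gap}
For every $\kappa>0$, there exists $c>0$ such that the following holds for $N\ge1/c$. With probability at least $1-e^{-cN}$, an algorithm with at most $cN$ queries fails to output $x\in\{-1,1\}^N$ such that $x_i\partial_iH(x)\ge\kappa$ for all but $cN$ indices $i$.
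\end{corollary}

\begin{proof}
Take an admissible $f$ equal to the sign function outside $(-\kappa,\kappa)$, and $b=0$. For small $c$, such an $x$ is an $(O(\sqrt c),1/2)$-stable fixed point.
\end{proof}

In the SK model, such configurations exist for small $\kappa$ \cite{DGZ}, and $N$ queries determine $H$. The linear number of queries in these two statements is therefore of the optimal order for that model.

We finally turn to optimization. For $\beta\in(0,\infty]$ and a step function $\gamma:[0,1]\to[0,\infty)$, let $\Phi_\gamma$ be the Cole--Hopf solution of
\[
\partial_t\Phi_\gamma+\tfrac12\xi''(t)\big(\partial_{uu}\Phi_\gamma+\gamma(t)(\partial_u\Phi_\gamma)^2\big)=0,\qquad\Phi_\gamma(1,u)=\tfrac1\beta\log\big(2\cosh(\beta u)\big),
\]
where the terminal condition is $|u|$ if $\beta=\infty$. Define
\[
\Par_\beta(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\xi''(t)\gamma(t)\,dt,\qquad\ALG=\inf_{\gamma\ge0}\Par_\infty(\gamma).
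\]
The infimum is not restricted to monotone $\gamma$. This is the extended Parisi formula of El Alaoui, Montanari and Sellke \cite{AMSopt}. They showed that a bounded number of gradient queries reaches energy $(\ALG-\varepsilon)N$, provided that the infimum is attained in a suitable class of functions.

\begin{theorem}[Hardness of optimization]\label{thm:alg}
For every $\varepsilon>0$, there exists $c>0$ such that for $N\ge1/c$, any algorithm with at most $cN$ queries and output $x\in[-1,1]^N$ satisfies
\[
\PP\big(H(x)\ge(\ALG+\varepsilon)N\big)\le e^{-cN}.
\]
\end{theorem}

All these results are lower bounds on the number of queries. They do not apply to algorithms that read all the coefficients of $H$, and we do not construct a sampler for the whole range $\beta<\beta_d$.

\subsection{Related work}

On trees, the hardness proofs of \cite{ABM,HM,Ho} use the independence of unexplored subtrees. Theorem~\ref{thm:decomp} below is our substitute for this branching property. Lee and Wu \cite{LW} gave samplers in total variation for the CREM at high temperature.

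For mixed Ising models, El Alaoui, Montanari and Sellke \cite{AMSsamp} sample in normalized Wasserstein distance at high temperature, with a bounded number of gradient evaluations for each fixed accuracy. Thus the second conclusion of Corollary~\ref{cor:KL} fails for small $\beta$. For the SK model, polynomial-time sampling in total variation is now known for all $\beta<1$; see e.g.\ \cite{LSS,DHMR}.

The closest hardness results concern \emph{stable} algorithms, whose output changes little when the disorder is perturbed. Replica symmetry breaking and shattering are obstructions to stable sampling \cite{AMSsamp,AMSshat}. For the pure Ising model with large $p$, Gamarnik, Jagannath and K{\i}z{\i}lda\u{g} \cite{GJK} proved shattering for $\sqrt{\log2}<\beta<\sqrt{2\log2}$. El Alaoui \cite{EA} extended this down to $(1+o_p(1))\beta_d$ and showed that stable algorithms return atypical configurations there. Huang and Sellke proved the analogue of Theorem~\ref{thm:alg} for Lipschitz algorithms and even mixtures \cite{HS}, and an analogue of Corollary~\ref{cor:gap} for low-degree polynomials \cite{HSwells}. Stability is a real restriction: in some diluted models, a quantum algorithm samples inside a shattered phase where stable algorithms fail \cite{ZSSJ}. Our class is not comparable to the stable one, and a single query followed by a discontinuous computation can already destroy stability. To our knowledge, no earlier hardness result for sampling reaches $\beta_d$ for a fixed $p\ge3$.

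Our proofs use several known ideas. Gaussian conditioning along an iteration is due to Bolthausen \cite{Bolt}. Celentano, Montanari and Wu \cite{CMW} used it to prove lower bounds for first-order methods with a bounded number of steps, and it underlies query lower bounds for eigenvector problems \cite{SER}. Li and Wei \cite{LiWei} combined it with bounds that are uniform over the span of the iterates, in order to follow message passing for polynomially many steps. Section~\ref{sec:alg} adapts the stochastic control interpretation of the Parisi functional \cite{ACuniq,AMSopt}. Section~\ref{sec:sampling} uses planting, as in \cite{ACO,AMSshat}, and the multi-sample approach to the TAP free energy \cite{Subag,CPS}.

\paragraph{Outline.}
Section~\ref{sec:decomp} writes the gradient, on the span of the queries, as a Gaussian field plus a reaction term. Section~\ref{sec:uniform} gives a uniform law of large numbers for this field. Theorems~\ref{thm:marginal} and~\ref{thm:alg} are proved in Sections~\ref{sec:marginal} and~\ref{sec:alg}. Section~\ref{sec:sampling} deduces Theorem~\ref{thm:sampling}, and Section~\ref{sec:open} lists some questions.

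\section{Decomposition of the gradient}\label{sec:decomp}

Fix an algorithm with $T\le N$ queries. By the Gram--Schmidt procedure, choose $e_1,\dots,e_T$, orthonormal for $\av{\cdot,\cdot}$, such that $e_k$ is a function of $x(1),\dots,x(k)$ and
\[
x(k)\in V_k:=\operatorname{span}(e_1,\dots,e_k).
\]
If $x(k)\in V_{k-1}$, any measurable choice of $e_k$ will do. On $\R^T$, we use the Euclidean product $a\cdot v$ and norm $|a|$. Set $Ba=\sum_ja_je_j$, so that $B$ is an isometry onto $V_T$. Let $\pi_s$ be the projection of $\R^T$ onto its first $s$ coordinates, and $\partial_v$ the derivative in the direction $v\in\R^T$.

\begin{theorem}\label{thm:decomp}
On an enlarged probability space, there are a filtration $(\F_s)_{0\le s\le T}$ and random polynomial maps $z:\R^T\to\R^N$ and $R:\R^T\to\R$ with the following properties.
\begin{enumerate}
\item For $s<T$, the vector $e_{s+1}$ is $\F_s$-measurable.
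\item The coordinates of $z$ are independent centered Gaussian processes with $\E[z_i(a)z_i(a')]=\xi'(a\cdot a')$. The map $z\circ\pi_s$ is $\F_s$-measurable, and $z-z\circ\pi_s$ is independent of $\F_s$.
\item For all $a\in\R^T$,
\begin{align}
\tfrac1NH(Ba)&=\av{z(a),Ba}+R(a),\label{eq:value}\\
\nabla H(Ba)&=z(a)+\sum_{j=1}^T\big(\av{\partial_jz(a),Ba}+\partial_jR(a)\big)e_j.\label{eq:grad}
\end{align}
\item If $T=o(N)$, then for all $r,\varepsilon>0$, w.o.p.\ $\sup_{|a|\le r}(|R(a)|+|\nabla R(a)|)\le\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $x\in\R^N$ in a deterministic orthonormal basis, with coordinates $a_1,\dots,a_N$. Comparing covariances gives
\begin{equation}\label{eq:expand}
H(x)=\sqrt N\sum_\alpha\sigma_\alpha g_\alpha a^\alpha,\qquad\sigma_\alpha^2=\lambda_{|\alpha|}^2\frac{|\alpha|!}{\alpha!},
\end{equation}
where $\alpha$ runs over multi-indices and the $g_\alpha$ are iid standard Gaussian. Terms of weight zero are omitted throughout. Let $\tp(\alpha)$ be the largest $j$ with $\alpha_j>0$, and let $1_j$ be the $j$-th unit multi-index.

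Let $H_s$ be the part of $H$ of degree at most one in the directions orthogonal to $V_s$. Then $H_0=0$, and $H_s$ has the same values and gradients as $H$ on $V_s$. Hence $e_{s+1}$ is measurable with respect to $\G_s=\sigma(U,e_1,\dots,e_s,H_1,\dots,H_s)$. We claim:
\begin{quote}
Given $\G_s$, in any $\G_s$-measurable orthonormal basis that starts with $e_1,\dots,e_s$, the coefficients $g_\alpha$ of the monomials of degree at least two in $(a_{s+1},\dots,a_N)$ are iid standard Gaussian.
\end{quote}
For $s=0$, this is \eqref{eq:expand}. Assume the claim for $s-1$, and complete $e_1,\dots,e_s$ to a $\G_{s-1}$-measurable basis by vectors $e^s_j$, $j>s$. In this basis, $H_s-H_{s-1}$ consists of two kinds of monomials:
\[
\text{(a) } a^\alpha\text{ with }\tp(\alpha)=s,\ \alpha_s\ge2;\qquad
\text{(b) } a^\alpha a_j\text{ with }\tp(\alpha)=s<j.
\]
Given $\G_{s-1}$, their coefficients are iid standard Gaussian and independent of the remaining ones, which make up $H-H_s$. The conditional law of $H-H_s$ is invariant under rotations of $V_s^\perp$. This proves the claim for $s$.

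Let $(\tilde g_{\alpha,j})$ be further iid standard Gaussian variables, and let $\F_s$ be generated by $\G_s$ and the $\tilde g_{\alpha,j}$ with $\tp(\alpha)\le s$. For $\alpha\ne0$ with $\tp(\alpha)=s\le T$, use the coefficients of type (b) revealed at step $s$ to define
\[
\zeta_\alpha=\frac1{\sqrt N}\Big(\sum_{j>s}g_{\alpha+1_j}e^s_j+\sum_{j\le s}\tilde g_{\alpha,j}e_j\Big).
\]
These vectors are $\F_s$-measurable. Given $\F_{s-1}$, they are independent standard Gaussian vectors of $\R^N$. Set
\[
z(a)=\sum_\alpha d_\alpha a^\alpha\zeta_\alpha,\qquad d_\alpha^2=\lambda_{|\alpha|+1}^2\frac{(|\alpha|+1)!}{\alpha!}.
\]
The multinomial theorem gives $\sum_\alpha d_\alpha^2a^\alpha(a')^\alpha=\xi'(a\cdot a')$. This proves the first two properties.

Note that $d_\alpha=\sigma_{\alpha+1_j}$ for $j>\tp(\alpha)$. Summing $H_s-H_{s-1}$ over $s$, we obtain for every $x\in\R^N$, with $a=(\av{x,e_j})_{j\le T}$,
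\[
\tfrac1NH_T(x)=\av{z(a),x}+R(a),\qquad
\sqrt N\,R(a)=\sum_{\alpha\text{ of type (a)}}\sigma_\alpha g_\alpha a^\alpha-\sum_\alpha\sum_{j\le\tp(\alpha)}d_\alpha\tilde g_{\alpha,j}a^\alpha a_j.
\]
Evaluating this identity and its gradient at $x=Ba$ gives \eqref{eq:value} and \eqref{eq:grad}.

All the Gaussian variables in $R$ are iid. For $|a|\le r$ and $|v|\le1$, the processes $R(a)$ and $\partial_vR(a)$ have variance at most $C_r/N$, and their canonical metrics are at most $C_r/\sqrt N$ times the Euclidean one. By Dudley's bound, their expected suprema are $O(\sqrt{T/N})$. The Borell--TIS inequality gives the last property.
\end{proof}

\section{Some uniform estimates}\label{sec:uniform}

In this section, $T=o(N)$. The coordinates of the output in the basis $(e_j)$ depend on the whole run. There are only $o(N)$ of them, so we can treat all their values at once.

Dudley's bound and the Borell--TIS inequality show that for every $r$ there is $C_r$ such that w.o.p.
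\begin{equation}\label{eq:bounded}
\|z(a)\|+\|\partial_vz(a)\|+\|\partial_v\partial_{v'}z(a)\|\le C_r\qquad\text{for all }|a|,|v|,|v'|\le r.
\end{equation}
Call $\psi:\R^3\to\R$ a \emph{test function} if $|\psi(u)-\psi(u')|\le C(1+|u|+|u'|)|u-u'|$ for some $C$. For $\theta=(a,a',v,w)\in(\R^T)^4$, put
\[
S(\theta)=\big\langle\psi\big(z(a)+Bw,\ z(a'),\ \partial_vz(a')\big)\big\rangle.
\]
If $w=\pi_{s+1}w$, then $Bw$ is $\F_s$-measurable. In that case, let $S_s(\theta)=\E[S(\theta)\mid\F_s]$ be obtained by integrating out $z-z\circ\pi_s$. This is done for deterministic $\theta$. We will afterwards evaluate the function $S_s$ at random points.

\begin{lemma}\label{lem:lln}
Let $\psi$ be a test function and $r,\varepsilon>0$. W.o.p., $|S(\theta)-S_s(\theta)|\le\varepsilon$ for all $0\le s<T$ and all $|\theta|\le r$ with $w=\pi_{s+1}w$.
\end{lemma}

\begin{proof}
The event \eqref{eq:bounded} implies the event $E_s\in\F_s$ that the same bounds hold for $z\circ\pi_s$. Fix $s$ and $\theta$, and condition on $\F_s$. On $E_s$, the three arguments of $\psi$ form a Gaussian element of $(\R^N)^3$ whose mean has bounded norm. Its fluctuations are iid over the $N$ coordinates, with bounded variance.

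By the Cauchy--Schwarz inequality, the map $A\mapsto\av{\psi(A)}$ is Lipschitz for $\|\cdot\|$ on bounded sets, and it grows at most quadratically. Apply Gaussian concentration to a Lipschitz extension of its restriction to a large ball. This gives, on $E_s$ and for large $N$,
\[
\PP\big(|S(\theta)-S_s(\theta)|>\varepsilon/2\mid\F_s\big)\le e^{-cN},
\]
with $c>0$ independent of $s$ and $\theta$. On \eqref{eq:bounded}, both $S$ and $S_s$ are Lipschitz in $\theta$, uniformly in $N$ and $s$. We conclude by a union bound over $s$ and over a net of size $e^{O(T)}=e^{o(N)}$.
\end{proof}

With $s=0$ and $w=0$, the lemma says that empirical averages of $z$ and its derivatives are uniformly close to Gaussian expectations.

\paragraph{Typical sequences.}
Each proof below uses countably many test functions. Call a sequence of outcomes $(\omega_N)$, defined along a subsequence of $N$, \emph{typical} if for every $r$ the bound \eqref{eq:bounded} eventually holds, and the errors in Theorem~\ref{thm:decomp}(4) and Lemma~\ref{lem:lln} tend to zero for each of these test functions.

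Suppose that $\PP(A_N)\ge e^{-o(N)}$ along a subsequence. Then $A_N$ eventually meets any finite intersection of events that hold w.o.p. By a diagonal argument, there is a typical sequence with $\omega_N\in A_N$. Thus a property holds w.o.p.\ as soon as no typical sequence violates it for all its $N$.

\begin{lemma}\label{lem:partition}
Let $a,w\in\R^T$ and $\kappa>0$. The set $\{1,\dots,T\}$ can be split into at most $1+2(|a|^2+|w|^2)/\kappa^2$ intervals $I$, each of which is a singleton or satisfies $|a_I|^2+|w_I|^2\le\kappa^2$. Here $a_I$ is $a$ with the coordinates outside $I$ set to zero.
\end{lemma}

\begin{proof}
Going from left to right, take each interval as long as possible. Any two consecutive intervals then carry a total squared norm larger than $\kappa^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:marginal}}\label{sec:marginal}

If the theorem fails, then along a subsequence there are algorithms with $T=o(N)$ that output an $(o(1),\eta)$-stable fixed point with probability at least $e^{-o(N)}$. Fix a typical sequence on which they succeed. Let $y=Ba$ be the output, and let $b$, $u$ and $q=|a|^2$ be as in Definition~\ref{def:stable}. Since $f$ and $f'$ are bounded, so are $q$ and $b$. By \eqref{eq:grad},
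\begin{equation}\label{eq:memory}
u=z(a)+Bw,\qquad\text{where}\qquad w\cdot v=\av{\partial_vz(a),f(u)}-\xi''(q)\av{f'(u)}\,a\cdot v+o(1)
\end{equation}
uniformly over unit vectors $v$. In particular, $|w|$ is bounded.

The vector $w$ is the part of the reaction term that the correction $by$ does not cancel. It records the way in which the algorithm arrived at $y$. We show that strict stability erases this record, starting from the last queries and going backwards.

\begin{lemma}\label{lem:memory}
We have $|w|\to0$.
\end{lemma}

\begin{proof}
Suppose that $|w|$ stays bounded away from zero along a subsequence. Let $A$ be a large integer and $\kappa\in(0,1)$ be small. The constants $C$ below depend on neither. Apply Lemma~\ref{lem:partition}. Passing to a further subsequence, we may assume that the number of intervals is constant and that each $|w_I|$ converges. Let $I$ be the last interval for which the limit $\rho$ is positive. Set
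\[
s=\min I,\qquad v=w_I/|w_I|,\qquad g=\partial_vz(a),\qquad u^\circ=z(a)+B\pi_sw,\qquad D=\|u-u^\circ\|.
\]
By the choice of $I$, we have $D=|w-\pi_sw|\le\rho+o(1)$. If $I$ is a singleton, then $D=o(1)$.

For deterministic values of the parameters, $B\pi_sw$ is $\F_{s-1}$-measurable. Moreover, $\pi_{s-1}v=0$, so $g$ is independent of $\F_{s-1}$. Given $\F_{s-1}$, the pair $(g_i,u_i^\circ)$ is therefore Gaussian, $g_i$ is centered, and
\begin{equation}\label{eq:cov}
\Var(g_i)=\xi''(q)+\xi'''(q)(a\cdot v)^2,\qquad\Cov(g_i,u_i^\circ)=\xi''(q)\,a\cdot v.
\end{equation}
Gaussian integration by parts and Lemma~\ref{lem:lln} at time $s-1$ give
\[
\av{g,f(u^\circ)}=\xi''(q)\av{f'(u^\circ)}\,a\cdot v+o(1).
\]
We subtract this from \eqref{eq:memory}. Since $w\cdot v\to\rho$ and $f'$ is Lipschitz,
\begin{equation}\label{eq:key}
\rho\le\av{g,f(u)-f(u^\circ)}+CD\,|a\cdot v|+o(1).
\end{equation}
If $I$ is a singleton, the right side tends to zero, which is a contradiction. Hence we may assume that $\rho\le\kappa$ and $|a\cdot v|\le\kappa$.

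Let $g^A$ be $g$ with its coordinates clipped to $[-A,A]$. We use Taylor's formula for $f$ against $g^A$, and the Lipschitz bound against $g-g^A$. This yields
\begin{equation}\label{eq:taylor}
\av{g,f(u)-f(u^\circ)}\le D\big(\|g^Af'(u^\circ)\|+CAD+C\|g-g^A\|\big).
\end{equation}
By Lemma~\ref{lem:lln} and the Gaussian tail of $g_i$, we have $\|g-g^A\|\le C/A+o(1)$.

By \eqref{eq:cov}, we can write $u_i^\circ=\tau g_i+u_i'$, where $|\tau|\le\kappa$ and $u_i'$ is independent of $g_i$ given $\F_{s-1}$. As $(f')^2$ is bounded and Lipschitz,
\[
\E\big[(g_i^A)^2f'(u_i^\circ)^2\mid\F_{s-1}\big]\le\E\big[g_i^2f'(u_i^\circ)^2\mid\F_{s-1}\big]\le\xi''(q)\,\E\big[f'(u_i^\circ)^2\mid\F_{s-1}\big]+C\kappa.
\]
We apply Lemma~\ref{lem:lln} to the two outer terms, and then use $D\le\kappa+o(1)$ and the stability condition:
\[
\|g^Af'(u^\circ)\|^2\le\xi''(q)\|f'(u)\|^2+C\kappa+o(1)\le1-\eta+C\kappa+o(1).
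\]
Inserting these bounds in \eqref{eq:key} and \eqref{eq:taylor}, and dividing by $\rho$, we obtain in the limit
\[
1\le\sqrt{1-\eta+C\kappa}+CA\kappa+C/A.
\]
This is false if $A$ is chosen large and then $\kappa$ small.
\end{proof}

We can now finish the proof of the theorem. By Lemma~\ref{lem:memory}, $\|u-z(a)\|\to0$. With $Y=\sqrt{\xi'(q)}\,Z$, Lemma~\ref{lem:lln} gives
\[
q=\E f(Y)^2+o(1),\qquad\xi''(q)\,\E f'(Y)^2\le1-\eta+o(1).
\]
Since $f$ is odd, $\E f(Y)=0$. The Gaussian Poincar\'e inequality and the bound $\xi'(q)\le q\xi''(q)$ imply
\[
q\le\xi'(q)\,\E f'(Y)^2+o(1)\le(1-\eta)q+o(1).
\]
This contradicts $q\ge\eta$.\qed

\section{Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

We prove a bound at all temperatures, since it is needed again in Section~\ref{sec:rsb}. Fix $\beta\in(0,\infty]$ and a step function $\gamma\ge0$. The functions $\Phi_\gamma(t,\cdot)$ are $1$-Lipschitz, and depend continuously on $t$ in the uniform norm. For $t\le t'$, $u,r\in\R$ and $\ell=\int_t^{t'}\xi''\gamma$, we have
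\begin{equation}\label{eq:control}
\E\,\Phi_\gamma\big(t',u+\ell r+\sqrt{\xi'(t')-\xi'(t)}\,Z\big)\le\Phi_\gamma(t,u)+\ell r^2/2.
\end{equation}
Indeed, let $dX=\xi''\gamma r\,dt+\sqrt{\xi''}\,dW$. By It\^o's formula, the drift of $\Phi_\gamma(t,X_t)$ is $\xi''\gamma\,(r\partial_u\Phi_\gamma-\frac12(\partial_u\Phi_\gamma)^2)$, which is at most $\xi''\gamma r^2/2$.

For $m\in[-1,1]^N$ with $q=\|m\|^2$, define
\[
J_\gamma(m)=\av{\Lambda_\gamma(q,m)}-\frac12\int_q^1t\xi''(t)\gamma(t)\,dt,\qquad
\Lambda_\gamma(q,r)=\inf_{u\in\R}\big(\Phi_\gamma(q,u)-ru\big).
\]
This depends on $\gamma$ only through its restriction to $[q,1]$.

\begin{proposition}\label{prop:parisi}
Let $T=o(N)$ and $\varepsilon>0$. W.o.p., every $m\in V_T\cap[-1,1]^N$ satisfies
\[
\tfrac1NH(m)+J_\gamma(m)\le\Par_\beta(\gamma)+\varepsilon.
\]
\end{proposition}

\begin{proof}
We work along a typical sequence, with test functions $\Phi_\gamma(t,\cdot)$ for rational $t$. By continuity, the errors in Lemma~\ref{lem:lln} then vanish uniformly in $t\in[0,1]$.

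Write $m=Ba$ and $q=|a|^2$. Let $(s_{k-1},s_k]$, $1\le k\le K$, be the intervals given by Lemma~\ref{lem:partition} with $w=0$ and a small $\kappa$. Put
\[
t_k=|\pi_{s_k}a|^2,\qquad\ell_k=\int_{t_{k-1}}^{t_k}\xi''\gamma,\qquad m^k=B\pi_{s_{k-1}+1}a,\qquad X^k=z(\pi_{s_k}a)+\sum_{j\le k}\ell_jm^j.
\]
For both kinds of intervals, $\av{m^k,m}=\|m^k\|^2\ge t_k-\kappa^2$.

For deterministic $a$, the vectors $X^{k-1}$ and $m^k$ are $\F_{s_{k-1}}$-measurable. The increment $z(\pi_{s_k}a)-z(\pi_{s_{k-1}}a)$ is independent of $\F_{s_{k-1}}$, and its coordinates have variance $\xi'(t_k)-\xi'(t_{k-1})$. By Lemma~\ref{lem:lln} and \eqref{eq:control},
\[
\av{\Phi_\gamma(t_k,X^k)}\le\av{\Phi_\gamma(t_{k-1},X^{k-1})}+\tfrac12\ell_k\|m^k\|^2+o(1).
\]
We sum these boundedly many inequalities. Together with \eqref{eq:value} and the definition of $\Lambda_\gamma$, they give
\begin{align*}
\tfrac1NH(m)+\av{\Lambda_\gamma(q,m)}
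&=\av{X^K,m}+\av{\Lambda_\gamma(q,m)}-\sum_k\ell_k\|m^k\|^2+o(1)\\
&\le\av{\Phi_\gamma(q,X^K)}-\sum_k\ell_k\|m^k\|^2+o(1)\\
&\le\Phi_\gamma(0,0)-\frac12\int_0^q(t-\kappa^2)\xi''(t)\gamma(t)\,dt+o(1).
\end{align*}
Taking $\kappa$ small proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
As in Section~\ref{sec:marginal}, it suffices to show that $H(x)<(\ALG+\varepsilon)N$ w.o.p.\ when $T=o(N)$. Let $\beta=\infty$. Apply \eqref{eq:control} with $t=q$, $t'=1$ and $r=\pm1$ of the same sign as $u$. This gives $\Phi_\gamma(q,u)\ge|u|+\frac12\int_q^1\xi''\gamma$, so $J_\gamma\ge0$. Now use Proposition~\ref{prop:parisi}, with error $\varepsilon/2$, for a $\gamma$ such that $\Par_\infty(\gamma)<\ALG+\varepsilon/2$.
\end{proof}

\section{Proof of hardness of sampling (Theorem~\ref{thm:sampling})}\label{sec:sampling}

We first collect the results on the free energy that we need. Let $\mathcal U_\beta$ be the set of nondecreasing step functions $[0,1]\to[0,\beta]$. For $m\in[-1,1]^N$, let $\mathcal B_n(m,\delta)$ be the set of $n$-tuples of configurations such that
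\[
\big|\av{x^j,m}-\|m\|^2\big|<\delta\quad\text{and}\quad\big|\av{x^j,x^k}-\|m\|^2\big|<\delta\qquad\text{for all }j\ne k.
\]

\begin{fact}\label{fact}
Let $\beta\in(0,\infty)$.
\begin{enumerate}
\item {\rm\cite{Tal,Pan}} $F(\beta)=\beta\inf_{\gamma\in\mathcal U_\beta}\Par_\beta(\gamma)$.
\item {\rm\cite{ACleg}} $F$ is a concave function of $\beta^2$.
\item {\rm\cite{ACuniq}} For $\gamma\in\mathcal U_\beta$, the function $\Phi_\gamma(t,\cdot)$ is even and $0\le\partial_{uu}\Phi_\gamma\le\beta$.
\item {\rm\cite[Theorem 1]{CPS}} Let $\varepsilon>0$. If $\delta$ is small enough and $n$ is large enough, then w.o.p., for all $m\in[-1,1]^N$,
\[
\frac1{nN}\log\sum_{\mathcal B_n(m,\delta)}e^{\beta\sum_j(H(x^j)-H(m))}\le\beta\inf_{\gamma\in\mathcal U_\beta}J_\gamma(m)+\varepsilon.
\]
\end{enumerate}
\end{fact}

By Jensen's inequality and the second item, $F(\beta)\le\log2+\beta^2\xi(1)/2$, with equality exactly when $\beta\le\beta_c$. We also use that $\frac1N\log\mathcal Z_\beta$ has sub-Gaussian fluctuations of order $N^{-1/2}$.

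\subsection{The case $\beta_d<\beta\le\beta_c$}

We show that a Gibbs sample leads to a stable fixed point after a bounded number of further queries. The natural choice $f=\tanh(\beta\,\cdot)$ could be marginal at exceptional values of $\beta$, so we perturb it.

\begin{lemma}\label{lem:f}
Let $\beta>\beta_d$. There exist $q\in(0,1)$ and an admissible $f$ such that, with $Y=\beta\xi'(q)+\sqrt{\xi'(q)}\,Z$,
\[
\E f(Y)=\E f(Y)^2=q,\qquad\xi''(q)\,\E f'(Y)^2<1.
\]
\end{lemma}

\begin{proof}
Let $f_0(u)=\tanh(\beta u)$. For any $q>0$, the density of $Y$ at $-u$ is $e^{-2\beta u}$ times its density at $u$. Hence $\E k(Y)=\E[k(Y)f_0(Y)]$ for every bounded odd $k$. With Gaussian integration by parts, this gives
\[
\varphi_\beta(q)=\E f_0(Y)=\E f_0(Y)^2,\qquad
\varphi_\beta'(q)=\beta^2\xi''(q)\,\E\big[(1-f_0^2)(1-f_0)(Y)\big]=\xi''(q)\,\E f_0'(Y)^2.
\]
The same computation shows that $\varphi_\beta(q)$ increases with $\beta$. So $\Delta(q)=\varphi_\beta(q)-q$ is positive at some $q_0\in(0,1)$. As $\Delta(1)<0$, there is a first zero $q_*>q_0$. Since $\log\Delta\to-\infty$ at $q_*$, the ratio $-\Delta'/\Delta$ is unbounded from above on $[q_0,q_*)$.

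For $q\in[q_0,q_*]$, let $k$ be the normalized component of $f_0^3$ orthogonal to $f_0$ in $L^2$ of the law of $Y$. It is admissible, and $\E k(Y)=0$. By compactness, $\xi''(q)\E k'(Y)^2\le C$ uniformly in $q$. Choose $q\in[q_0,q_*)$ with $\Delta'(q)+C\Delta(q)<0$, and set
\[
f=\frac q{\varphi_\beta(q)}f_0+\vartheta k,\qquad\vartheta^2=q-\frac{q^2}{\varphi_\beta(q)}\le\Delta(q),
\]
with the sign of $\vartheta$ such that $\vartheta\,\E[f_0'(Y)k'(Y)]\le0$. Then $\E f(Y)=\E f(Y)^2=q$, and
\[
\xi''(q)\,\E f'(Y)^2\le\varphi_\beta'(q)+C\vartheta^2\le1+\Delta'(q)+C\Delta(q)<1.\qedhere
\]
\end{proof}

The \emph{planted law} of a pair $(H,x)$ is
\begin{equation}\label{eq:planted}
\PP_{\rm pl}(dH,x)=\frac{\mathcal Z_\beta}{\E\mathcal Z_\beta}\,\mu_\beta(x)\,\PP(dH).
\end{equation}
Under this law, $x$ is uniform and $H(y)=H^\circ(y)+\beta N\xi(\av{x,y})$, where $H^\circ$ is independent of $x$ and has the original law of $H$.

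\begin{lemma}\label{lem:planted}
Let $f$ be as in Lemma~\ref{lem:f}. There exists $\eta>0$ with the following property. For every $\delta>0$, there is a deterministic procedure which takes $x$ as input, makes a bounded number of queries, and under $\PP_{\rm pl}$ outputs a $(\delta,\eta)$-stable fixed point for $f$ w.o.p.
\end{lemma}

\begin{proof}
Since $f$ is odd, we can change the signs of the coordinates and assume that $x=\one$. A query to $H$ determines the answer to the same query to $H^\circ$. We run Bolthausen's iteration \cite{Bolt} on $H^\circ$, with external field $h=\beta\xi'(q)$.

For $\rho\in[0,q]$, let $\Theta(\rho)=\E[f(Y)f(Y')]$, where $Y,Y'$ are jointly Gaussian copies of $Y$ with covariance $\xi'(\rho)$. By the Hermite expansion, $\Theta$ is nonnegative, nondecreasing and convex. Moreover, $\Theta(q)=q$ and $\Theta'(q)=\xi''(q)\E f'(Y)^2<1$. Hence the sequence $\rho_1=q^{3/2}$, $\rho_{k+1}=\Theta(\rho_k)$ converges to $q$. Put $b_k=\xi''(\rho_k)\E f'(Y)$ and
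\[
y^0=\sqrt q\,\one,\qquad u^k=h\one+\nabla H^\circ(y^k)-b_ky^{k-1},\qquad y^{k+1}=f(u^k),
\]
where the term $b_ky^{k-1}$ is absent for $k=0$.

Apply Theorem~\ref{thm:decomp} to $H^\circ$ and the queries $y^0,\dots,y^{K+1}$, and write $y^k=Ba^k$. We claim that along any typical sequence,
\begin{equation}\label{eq:se}
\|y^k\|^2\to q,\qquad\|u^k-h\one-z(a^k)\|\to0,
\end{equation}
and that for $k\ge1$, $\av{y^k}\to q$ and $\av{y^k,y^{k-1}}\to\rho_k$.

For $k=0$, Lemma~\ref{lem:lln} gives $\av{\partial_vz(a^0),y^0}\to0$ uniformly over unit $v$, so \eqref{eq:se} follows from \eqref{eq:grad}. If the claim holds up to $k-1$, then $\|y^k-f(h\one+z(a^{k-1}))\|\to0$. Lemma~\ref{lem:lln} gives the three scalar limits. With integration by parts, it also gives
\[
\av{\partial_vz(a^k),y^k}=\xi''(a^k\cdot a^{k-1})\,\E f'(Y)\;v\cdot a^{k-1}+o(1)
\]
uniformly over unit $v$. So the sum in \eqref{eq:grad} equals $b_ky^{k-1}$ up to a vector of norm $o(1)$. This proves the claim.

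The procedure outputs $y=y^K$. Take $b=\xi''(q)\E f'(Y)$. Then
\[
\nabla H(y)-by-u^K=\big(\beta\xi'(\av{y})-h\big)\one+b_Ky^{K-1}-by^K,\qquad y-f(u^K)=y^K-y^{K+1}.
\]
Since $\|y^k-y^{k-1}\|^2\to2(q-\rho_k)$, both vectors have vanishing norm as $N\to\infty$ and then $K\to\infty$. Also, $\av{f'(u^K)}\to\E f'(Y)$ and $\|f'(u^K)\|^2\to\E f'(Y)^2$. For large $K$, Definition~\ref{def:stable} therefore holds with $\eta=\frac12\min\{q,\,1-\xi''(q)\E f'(Y)^2\}$.
\end{proof}

Let $\delta$ be the constant $c$ of Theorem~\ref{thm:marginal} for these $f$ and $\eta$. Let $\mathcal W=\mathcal W(H)$ be the set of inputs $x$ on which the procedure succeeds. Then $\PP_{\rm pl}(x\notin\mathcal W)\le e^{-c_1N}$ for some $c_1>0$ and large $N$. As $\beta\le\beta_c$, we have $\mathcal Z_\beta\ge e^{-c_1N/2}\E\mathcal Z_\beta$ w.o.p. By \eqref{eq:planted}, $\E\mu_\beta(\mathcal W^c)$ is exponentially small.

On the other hand, a sampler with at most $\delta N/2$ queries, followed by the procedure, is an algorithm to which Theorem~\ref{thm:marginal} applies for large $N$. So $\E\nu(\mathcal W)\le e^{-\delta N}$. The result follows from
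\[
1-d_{\rm TV}(\nu,\mu_\beta)\le\nu(\mathcal W)+\mu_\beta(\mathcal W^c).
\]

\subsection{The case $\beta>\beta_c$ and $\beta^2\xi''(0)<1$}\label{sec:rsb}

Here we show that the average of several runs of a sampler would nearly maximize the TAP free energy. Proposition~\ref{prop:parisi} forbids this, because a non-monotone $\gamma$ does strictly better than the Parisi formula.

\begin{lemma}\label{lem:modify}
Let $\beta^2\xi''(0)<1$ and $q_1\in(0,1]$. There exist $t_0\in(0,q_1]$, $\Gamma>\beta$ and $c_2>0$ such that for every $\gamma\in\mathcal U_\beta$, the function $\gamma'$ equal to $\Gamma$ on $[0,t_0)$ and to $\gamma$ elsewhere satisfies $\Par_\beta(\gamma')\le\Par_\beta(\gamma)-c_2$.
\end{lemma}

\begin{proof}
Fix $\Gamma>\beta$ with $\Gamma\beta^2\xi''(0)<\Gamma-\beta$. Let $s=\xi'(t_0)$ and $W=\Phi_\gamma(t_0,\sqrt s\,Z)$. By \eqref{eq:control} with $r=0$ and the Cole--Hopf formula,
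\[
\Phi_\gamma(0,0)\ge\E W,\qquad\Phi_{\gamma'}(0,0)=\Gamma^{-1}\log\E e^{\Gamma W}.
\]
By Fact~\ref{fact}(3), $0\le W-\Phi_\gamma(t_0,0)\le\beta sZ^2/2$. Moreover, $W$ is even in $Z$, so its Hermite expansion has no linear term, and
\[
\Var W\le\tfrac12s^2\,\E\big[\partial_{uu}\Phi_\gamma(t_0,\sqrt s\,Z)^2\big]\le\beta^2s^2/2.
\]
Expanding the exponential gives $\Phi_{\gamma'}(0,0)-\Phi_\gamma(0,0)\le\Gamma\beta^2s^2/4+O(s^3)$ as $t_0\to0$, uniformly in $\gamma$. As $\xi''$ is nondecreasing, $\int_0^{t_0}t\xi''(t)\,dt\ge t_0s/2$. Therefore
\[
\Par_\beta(\gamma')-\Par_\beta(\gamma)\le\frac{st_0}4\Big(\Gamma\beta^2\frac s{t_0}-(\Gamma-\beta)+O(t_0)\Big).
\]
Since $s>0$ and $s/t_0\to\xi''(0)$, this is negative for small $t_0$.
\end{proof}

Suppose that Theorem~\ref{thm:sampling} fails. Then along a subsequence there are algorithms with $T=o(N)$ such that
\[
2\alpha:=\E M\ge e^{-o(N)},\qquad\text{where}\quad M=\sum_x\min\{\nu(x),\mu_\beta(x)\}.
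\]
The event $\{M\ge\alpha\}$ has probability at least $\alpha$. Let $\bar\PP$ be $\PP$ conditioned on it, and let $\bar\nu=\min\{\nu,\mu_\beta\}/M$.

\paragraph{Step 1: a small tilt creates overlap.}
Let $H'$ be an independent copy of the unconditioned Hamiltonian. Define $\nu_s(x)\propto\bar\nu(x)e^{\beta\sqrt sH'(x)}$ and
\[
\phi(s)=\frac1N\bar\E\log\sum_x\bar\nu(x)e^{\beta\sqrt sH'(x)}.
\]
Then $\phi(0)=0$. By Gaussian integration by parts, $\phi'(s)=\frac{\beta^2}2\big(\xi(1)-\bar\E\,\xi(\av{x^1,x^2})\big)$, where $x^1,x^2$ are independent samples from $\nu_s$. For fixed $s$, the bound $\bar\nu\le\mu_\beta/\alpha$, concentration of the free energy and Fact~\ref{fact}(2) give
\[
\phi(s)\le F(\beta\sqrt{1+s})-F(\beta)+o(1)\le s\,(F(\beta)-\log2)+o(1).
\]
Now $F(\beta)-\log2<\beta^2\xi(1)/2$, and $\xi(r)\le\xi(1)r^2$ on $[-1,1]$. By the mean value theorem and a diagonal argument, there are $q_1>0$ and $s_N\to0$ such that samples from $\nu_{s_N}$ satisfy
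\begin{equation}\label{eq:overlap}
\bar\E\av{x^1,x^2}^2\ge4q_1.
\end{equation}

Fix $L$, and let $x^1,\dots,x^L$ be independent samples from $\nu_{s_N}$. With probability tending to one, $\max_x|H'(x)|\le CN$, and then $\nu_{s_N}\le e^{o(N)}\min\{\nu,\mu_\beta\}$. This has the following consequence.
\begin{quote}
$(*)$ Suppose that a property of $(H,x^1,\dots,x^L)$ holds w.o.p.\ under $\PP$ for independent samples from $\nu$, or for independent samples from $\mu_\beta$. Then, for samples from $\nu_{s_N}$, it holds with $\bar\PP$-probability tending to one.
\end{quote}

Take $t_0$, $\Gamma$ and $c_2$ from Lemma~\ref{lem:modify}, and let $0<\varepsilon<\beta c_2/6$. By Fact~\ref{fact}(1), choose $\gamma\in\mathcal U_\beta$ with $\beta\Par_\beta(\gamma)\le F(\beta)+\varepsilon$. Choose $\delta$ and $n$ as in Fact~\ref{fact}(4), with $n>4/\delta$ and $\log(n+1)<2\varepsilon n$.

\paragraph{Step 2: many samples lie in one band.}
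By \eqref{eq:overlap}, we have $L^{-2}\sum_{j,k}\av{x^j,x^k}^2\ge2q_1$ with $\bar\PP$-probability at least $2q_1$. On this event, the positive operator $y\mapsto L^{-1}\sum_j\av{x^j,y}x^j$ has trace one, and its square has trace at least $2q_1$. So there is a unit vector $e$ with $L^{-1}\sum_j\av{x^j,e}^2\ge2q_1$. After possibly changing the sign of $e$, at least $q_1L/2$ of the samples satisfy $\av{x^j,e}\ge\sqrt{q_1}$.

If $L$ is large enough, Ramsey's theorem gives $n$ of these samples whose pairwise overlaps lie in one interval of length $\delta/2$. Let $m$ be their average. Then $\|m\|^2\ge\av{m,e}^2\ge q_1$. Since $n>4/\delta$, the $n$ samples form an element of $\mathcal B_n(m,\delta)$.

\paragraph{Step 3: two bounds on the TAP free energy of $m$.}
By Fact~\ref{fact}(4) and concentration of $\log\mathcal Z_\beta$, w.o.p.\ every $m'\in[-1,1]^N$ with $\beta(H(m')/N+J_\gamma(m'))<F(\beta)-4\varepsilon$ satisfies
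\[
\mu_\beta^{\otimes n}\big(\mathcal B_n(m',\delta)\big)\le e^{-2\varepsilon nN}.
\]
An average of $n$ configurations takes at most $(n+1)^N$ values. We take a union bound over these values and over the $n$-element subsets of the $L$ samples, and apply $(*)$. On the event of Step 2, outside a set of vanishing probability, we get
\begin{equation}\label{eq:lower}
\beta\big(\tfrac1NH(m)+J_\gamma(m)\big)\ge F(\beta)-4\varepsilon.
\end{equation}

On the other hand, $L$ independent runs of the sampler form one algorithm with $LT=o(N)$ queries. Every average of their outputs lies in the span of its queries. We apply Proposition~\ref{prop:parisi} to $\gamma'$, and then $(*)$. Since $\|m\|^2\ge q_1\ge t_0$, we have $J_\gamma(m)=J_{\gamma'}(m)$. Hence, outside a set of vanishing probability,
\[
\beta\big(\tfrac1NH(m)+J_\gamma(m)\big)\le\beta\Par_\beta(\gamma')+\varepsilon\le F(\beta)+2\varepsilon-\beta c_2.
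\]
As $6\varepsilon<\beta c_2$, this contradicts \eqref{eq:lower}. The proof of Theorem~\ref{thm:sampling} is complete.\qed

\section{Open questions and further directions}\label{sec:open}

\begin{enumerate}
\item For every $\beta<\beta_d$ and $\varepsilon>0$, does a bounded number of gradient queries suffice to reach a divergence of at most $\varepsilon N$? Together with Theorem~\ref{thm:sampling}, this would identify $\beta_d$ as the exact threshold of the pure models in the query model.

\item Our proof does not determine the smallest specific relative entropy that $o(N)$ queries can achieve in an Ising model. The formula of \cite{Ho} for the CREM suggests the value
\[
F(\beta)-\beta\inf_{0\le\gamma\le\beta}\Par_\beta(\gamma),
\]
where $\gamma$ need not be monotone. Formally, the first-order condition for $\gamma\equiv\beta$ to be a minimizer is $\varphi_\beta(q)\le q$ for all $q$, which is consistent with Theorem~\ref{thm:sampling}.

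\item Theorem~\ref{thm:sampling} does not cover the SK model at $\beta>1$. Can $o(N)$ gradient queries produce a sample that is close to the Gibbs measure in Wasserstein distance there? This would be the counterpart of the low-temperature problem studied in \cite{HM}, where hardness comes from effects below the exponential scale.
\end{enumerate}

\end{document}
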